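\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{conj}{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bt}{\mathbf t}
\newcommand{\vt}{\vartheta}
\newcommand{\rr}{\mathsf r}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
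\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\age}{age}

\title{\bf WDVV Equations and Quasi-Modularity for Calabi-Yau 3-folds with Toric Degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the BCOV Feynman rule, with algebraic amplitudes, in all genera and all K\"ahler parameters, for compact Calabi-Yau 3-folds that have a simple toric degeneration in the sense of Gross and Siebert. The result holds more generally for minimal toroidal degenerations whose open strata have no pure cohomology in positive degree. The Gromov-Witten correlation functions are polynomials in finitely many propagators, with coefficients that are algebraic functions of $b_2$ moduli. The propagators satisfy Ramanujan identities and the polynomials satisfy the holomorphic anomaly equations. The proof needs no ambient variety and no formula for the genus zero invariants of the 3-fold. It rests on the WDVV equations of root stacks over the symmetric powers of the degeneration.
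\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

Mirror symmetry predicts that the Gromov-Witten (GW) potentials of a Calabi-Yau (CY) manifold behave like quasi-modular forms \cite{BCOV,ABK}. For a 3-fold, functions on an algebraic moduli space replace modular functions, and finitely many \emph{propagators} replace the Eisenstein series. The potentials of all genera should be polynomials in the propagators \cite{YY,AL,AMSY}.

For compact 3-folds this is known in few cases. Chang-Guo-Li \cite{CGL} and Guo-Janda-Ruan \cite{GJR} treated the quintic, and Lei \cite{Lei} treated three further one-parameter hypersurfaces. Their proofs use torus localization on moduli spaces built from the equation of the 3-fold. There are also results for toric CY 3-folds \cite{FLYZ}, for quotients of Fermat hypersurfaces \cite{IMRS}, and for the fibre directions of the Schoen 3-fold \cite{OP}.

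In dimension one, Shen and Zhou \cite{SZ} found an intrinsic argument, building on \cite{ST,KS} and extending the results of \cite{MR}. On an elliptic orbifold curve the divisor class is a product of twisted sectors, and for this reason the WDVV equations close up into Ramanujan identities. They expected the method to extend to higher dimension. For a smooth CY 3-fold there are two obstacles. The WDVV equations are empty, and tautological relations do not reduce higher genus to genus zero.

We remove both obstacles by using a degeneration. Taking roots along the central fibre creates twisted sectors, and taking symmetric powers over the base brings all genera into genus zero.

\subsection{Gromov-Witten theory of Calabi-Yau 3-folds}

Let $X$ be a smooth projective 3-fold with $K_X$ trivial and $b_1(X)=0$. Put $h=b_2(X)$. The \emph{degree} of a cohomology class always means half of its real degree. Let $L_1,\dots,L_h$ be ample classes forming a basis of $H^2(X,\Q)$; they are chosen in Section \ref{sec:orb}. The GW classes are
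\[
\Omega_{g,n}(\alpha_1,\dots,\alpha_n)=\sum_\beta\prod_a q_a^{L_a\cdot\beta}\;\mathrm{st}_*\Big(\prod_i\mathrm{ev}_i^*\alpha_i\cap[\Mb_{g,n}(X,\beta)]^{\rm vir}\Big),
\]
where $\mathrm{st}$ is the map to $\Mb_{g,n}$. Let $\kappa$ be the algebraic closure of $\C(y_1,\dots,y_h)$, and let $F$ be the algebraically closed field of Puiseux series in $q$ over $\kappa$. We set $q_a=y_aq$, so that $\Omega$ has coefficients in $F$. We write $\theta_a=y_a\partial_{y_a}$ and $\theta=q\partial_q$. On series in $q_1,\dots,q_h$ the derivation $\theta_a$ acts as $q_a\partial_{q_a}$.

Let $\cG$ be the algebraic group of all $R(z)=\sum_jR_jz^j\in\End(H^{\rm ev}(X))[z]$ such that $R_j$ lowers degree by $j$ and $R(-z)^*R(z)=1$. It is a parabolic subgroup of $\mathrm{Sp}_{2h+2}$, of dimension $(3h^2+5h+4)/2$. Extend $R$ by the identity on $H^3(X)$, and define the scalar $c$ by $R\one=c\one$. The Givental action \cite{Giv,PPZ} is the sum over stable graphs
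\begin{equation}\label{eq:feynman}
(R.\Omega)_{g,n}(\alpha_1,\dots,\alpha_n)=\sum_\Gamma\frac1{|\mathrm{Aut}\,\Gamma|}\,\iota_{\Gamma*}\prod_vc^{2g_v-2+n_v}\,\Omega_{g_v,n_v}.
\end{equation}
Here $R^{-1}(\psi)\alpha_i$ is inserted at the $i$-th leg. At each edge one inserts
\[
\frac{1-R^{-1}(\psi')\otimes R^{-1}(\psi'')}{\psi'+\psi''}
\]
applied to the diagonal class. This is the BCOV Feynman rule, and the entries of $R$ encode the propagators. We use the following form of the prediction.

\begin{conj}
There are an algebraically closed subfield $K\subset F$ of transcendence degree $h$ over $\C$, and an element $R\in\cG(F)$, such that all the classes $(R.\Omega)_{g,n}$ have coefficients in $K$.
\end{conj}

The field $K$ is the field of algebraic functions on the K\"ahler moduli space, and its embedding in $F$ is the mirror map. The same $K$ and $R$ must work for every genus.

\subsection{Degenerations and Ramanujan identities}

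\begin{dfn}
A \emph{cellular degeneration} of $X$ is a flat projective family $\cX\to S$ over a smooth curve, smooth away from a point $0\in S$ and having $X$ as a fibre, with the following properties. We write $t$ for a local parameter at $0$.
\begin{itemize}
\item[(C1)] \'Etale locally along $\cX_0$, the space $\cX$ is the product of a smooth variety and the toric variety of the cone over a lattice polytope, and $t$ is the height character. The components of $\cX_0$ are normal.
\item[(C2)] $K_\cX$ has degree zero on every curve in $\cX_0$.
\item[(C3)] Every open stratum $U$ of $\cX_0$ has $W_jH^j(U,\Q)=0$ for all $j>0$.
\end{itemize}
\end{dfn}

Conditions (C1) and (C2) hold for a minimal semistable model. Condition (C3) holds, for instance, when $U$ is open in a torus.

\begin{thm}\label{thm:main}
The Conjecture holds for every CY 3-fold that has a cellular degeneration.
\end{thm}

\begin{thm}\label{thm:toric}
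The Conjecture holds for every CY 3-fold that is deformation equivalent to the general fibre of a projective simple toric degeneration.
\end{thm}

The hypothesis of Theorem \ref{thm:toric} is recalled in Appendix \ref{app}. These are the 3-folds of the Gross-Siebert program. They include the Batyrev-Borisov complete intersections \cite{Gross}. The reconstruction theorem \cite{GS} produces them from affine manifolds, with no ambient variety; see \cite{Prince} for families built in this way.

\begin{cor}\label{cor:main}
For $X$ as above, one can choose $K$ and $R$ so that the following hold. Let $M\subset F$ be the $K$-algebra generated by the entries of $R$.
\begin{enumerate}
\item \emph{(Polynomiality.)} All ancestor GW correlation functions of $X$ lie in $M$.
\item \emph{(Ramanujan identities.)} The ring $M$ is closed under $\theta_1,\dots,\theta_h$. The quantum connection on $H^{\rm ev}(X)$ is gauge equivalent to a flat connection defined over $K$.
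\item \emph{(Holomorphic anomaly equations.)} There are classes $\widetilde\Omega$ with coefficients in the coordinate ring $K[\cG]$ whose value at $R$ is $\Omega$, and
\[
\partial_\rr\widetilde\Omega=\rr.\widetilde\Omega\qquad\text{for all }\rr\in\Lie\cG,
\]
where $(\partial_\rr f)(\rho)=\frac{d}{d\epsilon}f(\rho e^{-\epsilon\rr})|_{\epsilon=0}$.
\item The correlation functions of all genera together generate a differential field of transcendence degree at most $(3h^2+7h+4)/2$.
\end{enumerate}
\end{cor}

For example, a symmetric tensor $S^{ab}$ defines an element $\rr=zS$ with $S:H^4\to H^2$. For this element and $g\ge2$, the right side of the equation in (3) integrates over $\Mb_g$ to the familiar expression
\[
\frac12\sum_{a,b}S^{ab}\Big(\theta_a\theta_bF_{g-1}+\sum_{0<g'<g}\theta_aF_{g'}\,\theta_bF_{g-g'}\Big).
\]

\subsection{Symmetric powers and modularity at higher genus}

We construct a CY orbifold $Z\to S$ with general fibre $\Sym^kX=[X^k/S_k]$ and with roots of large order along the central fibre. The divisor class is not a product of twisted sectors on $Z$. By (C3), however, it becomes a combination of such products after multiplication by one twisted sector. So the mechanism of \cite{SZ} works locally on the spectrum of the ring generated by the twisted sectors.

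This says that the whole genus zero theory of $Z$ is locally constant in the direction of $\theta$. We deduce that it is locally constant in the direction of \emph{every} derivation of $F$, continuous or not. These local statements glue, and they show that every derivation acts on the theory of $\Sym^kX$ by a Givental transformation. Finally, the genus zero theory of $\Sym^kX$ contains the higher genus theory of $X$.

Several ingredients come from earlier work. The passage from symmetric powers to higher genus is due to Costello \cite{Cos}. The ring of twisted sectors of a multi-root stack was introduced by Tseng and You \cite{TY}, and Johnston \cite{Joh} compared it with the intrinsic mirror of Gross and Siebert. Descent to the constants of a differential field is used in the manner of Buium \cite{Bui}. The formulation of modularity through the Givental action follows \cite{ABK,CI}.

\subsection{Future directions}

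We prove that the amplitudes $R.\Omega$ are algebraic functions. Physics predicts more: they should be rational on one fixed moduli space, with prescribed poles. We do not prove this, and we do not identify $K$ with the field of moduli of a previously known mirror family. It would also be desirable to remove (C3) and treat all maximal degenerations.

\subsection*{Outline of the paper}

Section \ref{sec:geom} constructs $Z$. Section \ref{sec:ring} derives a graded ring and first order differential equations from its WDVV equations. Section \ref{sec:conn} extends the quantum connection to all derivations of $F$. Section \ref{sec:genus} proves Theorem \ref{thm:main} and Corollary \ref{cor:main}. Appendix \ref{app} deduces Theorem \ref{thm:toric}.

\section{Root stacks over symmetric powers of a degeneration}\label{sec:geom}

\subsection{The orbifold}\label{sec:orb}

Fix a cellular degeneration. Condition (C3) passes to products. It also passes to torsors under split tori, since these are open in vector bundles. The long exact sequence in Borel-Moore homology gives the following principle.
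\begin{itemize}
\item[($*$)] If a proper rational homology manifold is stratified by smooth varieties satisfying (C3), then its cohomology is spanned by the classes of the closures of the strata.
\end{itemize}

After a projective triangulation without new vertices, we may assume that the polytopes in (C1) are simplices. The monodromy on $H^2(X)$ is unipotent, and it is finite because $h^{2,0}=0$. So the monodromy on $H^{\rm ev}(X)$ is trivial. By the local invariant cycle theorem and ($*$), we can perturb and rescale a relatively ample class to get integral classes $L_1,\dots,L_h$ near $\cX_0$ which are ample on all fibres and give a basis of $H^2(X,\Q)$.

By (C3), the minimal strata of $\cX_0$ are points and the one-dimensional strata are rational. By (C2), the closure of each of the latter contains exactly two point strata. So the dual complex $B$ has pure dimension 3, and each 2-cell lies in two 3-cells.

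Fix $k\ge3$ and put $G=S_k$. The fibre product $Y^\natural=\cX\times_S\dots\times_S\cX$ is toroidal, and its cone complex is the cone over $B^k$. The function $t$ defines the \emph{height} $\hgt$ on this complex. The lattice $\Lambda_\tau$ of a cone $\tau$ is $\ZZ$ plus the tangent lattices of its $k$ factors. It is therefore a permutation module for the stabilizer of $\tau$.

Let $\Sigma$ be the cone over the barycentric subdivision of $B^k$. Its vertices $v$ lie at height one. The \emph{colour} of $v$ is the dimension of the cell with barycentre $v$. The vertices of a cone have different colours, so an element of $G$ that stabilizes a cone fixes it pointwise. The fixed subcomplex $\Sigma^g$ has pure dimension $3\ell(g)+1$, where $\ell(g)$ is the number of cycles of $g$. In particular, cones of codimension at most one have trivial stabilizer.

Choose $n_0$ such that all points $n_0v$ are integral. Let $r$ be a large multiple of $n_0$, and put $\rho_v=rv$. Let $Y\to Y^\natural$ be the smooth toroidal Deligne-Mumford stack defined by $\Sigma$ and the ray generators $\rho_v$, as in \cite{BCS}. Call its boundary divisors $D_v$, and put
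\[
Z=[Y/G].
\]
The divisor $r\sum D_v$ is the central fibre, and $K_Y+\sum D_v$ is pulled back from $Y^\natural$. So $c_1(Z)$ vanishes on all curves in fibres.

\medskip\noindent\textbf{Convention.} A quantity is \emph{bounded} if it has a bound independent of $r$. We take $r$ large compared with the finitely many bounded quantities that occur.
\medskip

We also write $L_a$ for the sum of the pullbacks of $L_a$ from the $k$ factors. Choose a $G$-invariant rational class $L$, independent of $r$, which is relatively ample on the coarse space of $Y$ and differs from $\sum L_a$ by boundary divisors. A curve class $\beta$ is given the weight $q^{L\cdot\beta}\prod y_a^{L_a\cdot\beta}$. This lies in $\cO=\C[y][[\varpi]]$, where $\varpi$ is a suitable root of $q$.

\subsection{Twisted sectors}

For a point $p$ of $\Sigma$, write $p=\sum p_v\rho_v$ in the smallest cone containing $p$. Let $\Pi_g$ be the set of points of $\Sigma^g$ that are $g$-averages $\bar n$ of elements $n\in\Lambda_\tau$, for a $g$-stable cone $\tau$ over $B^k$. Put $\age(g)=\frac32(k-\ell(g))$.

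\begin{lem}\label{lem:inertia}
The inertia stack of $Z$ is $[\coprod Y_{g,p}/G]$, where $g\in G$ and $p\in\Pi_g$ has all $p_v<1$. The component $Y_{g,p}$ has age $\age(g)+\hgt(p)/r$, and $\cO(D_v)$ has age $p_v$ on it. It has one closed stratum for each cone $\sigma\in\Sigma^g$ containing $p$, cut out transversally by the $D_v$ with $v\in\sigma$ and $p_v=0$. For $\sigma\ne0$, the cohomology of this stratum is spanned by the strata that it contains.
\end{lem}

\begin{proof}
Only strata of fixed cones $\sigma$ contain $g$-fixed points. Over a fixed point of $Y^\natural$ in the stratum $\tau$, the stratum of $\sigma$ is $[T/\mathbb G_m^\sigma]$. Here $T=\Lambda_\tau\otimes\C^*$, and $\mathbb G_m^\sigma$ acts through the $\rho_v$. A fixed point is a pair $(u,\lambda)$ with $gu=\rho(\lambda)u$. Write $\lambda_v=e^{2\pi ip_v}$. Taking logarithms and averaging shows that solutions exist exactly when $p\in\Pi_g$. They form a coset of $T^g$, which is a torus because $\Lambda_\tau$ is a permutation module. So each open stratum is a gerbe over a torus torsor over a product of $\ell(g)$ open strata of $\cX_0$, and ($*$) applies. The age is $\sum p_v$ plus the age of the logarithmic tangent bundle, on which $g$ permutes $k$ copies of a bundle of rank 3.
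\end{proof}

\subsection{The state space}

Shrink $S$ to a disc, so that the inertia stack retracts to its central fibre. The evaluation maps are proper, so the genus zero operations \cite{AGV} are defined on its cohomology. They are given by algebraic cycles and respect weights. Let $H$ be the pure quotient $\bigoplus_jH^j/W_{j-1}$, graded with the age shift. It inherits the big quantum product $\circ$.

Thus $H$ is the $G$-invariant part of the sum of the spaces $H^*(Y_{g,p})$ for $p\neq0$ and the spaces
\begin{equation}\label{eq:pure}
\ker\Big(\bigoplus_vH^*(Y_{g,0}\cap D_v)\longrightarrow\bigoplus_{v,w}H^*(Y_{g,0}\cap D_v\cap D_w)\Big).
\end{equation}
Let $I\subset H$ be the image of the compactly supported cohomology. It is a quantum ideal with a perfect invariant pairing, and it is spanned by the strata with $\sigma\ne0$. The Clemens-Schmid sequence holds for orbifolds by the decomposition theorem. It identifies
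\[
V:=H/I
\]
with the monodromy invariant part of $H^*_{\rm CR}(\Sym^kX)$, modulo the radical of the pairing. By deformation invariance, the operations induced on $V$ are those of $\Sym^kX$.

All operations are homogeneous, since $c_1=0$. They are also additive in the height modulo $r$, since $\cO(\sum D_v)$ has degree zero on curves and age $\hgt(p)/r$. Insertions with $g=1$ preserve the decomposition of $H$ by conjugacy classes $[g]$.

\section{From WDVV equations to first order differential equations}\label{sec:ring}

\subsection{The ring of twisted sectors}

Let $\widetilde N_g^0$ have basis $\vt_{g,p}$ for $p\in\Pi_g$. Put $\widetilde A^0=\widetilde N_1^0$ and $\vt_a=\vt_{1,a}$. Define $\vt_a\vt_{g,p}=\vt_{g,a+p}$ if $a$ and $p$ lie in a common cone of $\Sigma^g$, and define it to be zero otherwise. Then $\widetilde N^0_g$ is a finite module over the Stanley-Reisner ring $\widetilde A^0$. It is graded by height and independent of $r$. As in \cite{BCS}, the map
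\[
\vt_{g,p}\longmapsto\prod_vD_v^{\lfloor p_v\rfloor}\,\one_{g,\langle p\rangle}
\]
is compatible with the Chen-Ruan product. Here $\langle p\rangle$ is the fractional part, and $\one_{g,p}$ is the unit of $Y_{g,p}$. By Lemma \ref{lem:inertia}, the $G$-invariants of positive height map onto $I$.

The classes $\vt_{g,p}$ of height less than $r$ form a basis of the part of the $g$-sector of degree less than $\age(g)+1$. So the small quantum product of $Y$ deforms $\widetilde A^0$ in these heights. Let a class of $Y$ act on the $g$-sector of $[Y/\langle g\rangle]$ by quantum multiplication with its $g$-average. This defines a module structure, by the equivariant WDVV equation (compare \cite{JKK}). Indeed, consider four-pointed maps with monodromies $(g,g^{-1},1,1)$, with the last two points lifted to the cyclic cover. The ratio of the lifts is a map to $\mathbb P^1$. Its fibre over $1$ computes the action of a product, and its fibre over $0$ computes the composite of the two actions.

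The generators, relations and syzygies of $\widetilde A^0$ and $\widetilde N^0_g$ have bounded height. Hence the deformed relations define flat graded deformations $\widetilde A$ and $\widetilde N_g$ over $\cO$, in all heights. Put
\[
A=\widetilde A^G,\qquad N_{[g]}=\Big(\bigoplus_{g'\in[g]}\widetilde N_{g'}\Big)^G,\qquad N=\bigoplus_{[g]}N_{[g]}.
\]
Thus $A=N_{[1]}$. We write $N_+$ for the part of positive height. We need to compute only one kind of GW invariant of positive degree.

\begin{lem}\label{lem:wall}
Let $\sigma\in\Sigma$ have codimension one. Let $C$ be its closed stratum, and let $d$ be the $L$-degree of the coarse curve of $C$. There are lattice points $a_\pm$ in the two adjacent maximal cones, at lattice distance one from $\sigma$, and a point $b$ interior to $\sigma$, such that
\[
\vt_{a_+}\vt_{a_-}\equiv\gamma\,q^d\prod_ay_a^{L_a\cdot C}\;\vt_b\pmod{\varpi q^d},\qquad\gamma>0.
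\]
Moreover $D_v\cdot C=(a_+)_v+(a_-)_v-b_v$ for all $v$.
\end{lem}

\begin{proof}
There is a bounded $n_1$ with $|D_v\cdot\beta|\le n_1/r$ for all effective $\beta$ with $L\cdot\beta\le d$. Choose $a_\pm$ of bounded height with $(a_\pm)_v\ge3n_1/r$ for all $v\in\sigma$. The sectors of $a_\pm$ lie at the two point strata of $C$.

Consider a three-pointed stable map of degree at most $d$ that contributes to the product. Fix $v\in\sigma$. On any subcurve, the degree of $\cO(D_v)$ is congruent to the sum of its ages modulo $\ZZ$. So $\cO(D_v)$ has age at least $2n_1/r$ at the three markings, and at both branches of every node that separates markings. On a component not contained in $D_v$, the degree is at least the sum of the ages. Therefore the subtree spanned by the markings maps into $C$.

This subtree joins the two point strata, so it uses up the whole degree $d$. The map thus has a single non-constant component, which has degree one over the coarse curve of $C$. The congruences for the ages now determine the output sector $b$, and they give the stated formula for $D_v\cdot C$. Such maps exist for every position of the third marking, since gerbes on an affine curve are trivial. They are unobstructed: the tangent bundle of $C$ has a nonzero section, and the push-forward of each normal summand $\cO(D_v)$ to the coarse source curve has degree $-1$. Hence the invariant is positive.
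\end{proof}

\begin{lem}\label{lem:rank}
Over $F$, the module $N_{[g]}$ is pure of dimension $3\ell(g)+1$. It has length one at each generic point of its support.
\end{lem}

\begin{proof}
Purity holds at $q=0$ and is an open condition. By flatness, it suffices to prove the second claim after setting $y=0$, over an algebraic closure of $\C((\varpi))$.

At $y=0$, only curves lying over a point of $Y^\natural$ contribute. Suppose that such a curve, over the $g$-stable stratum $\tau$, contributes $\vt_{g,p'}$ to $\vt_a\vt_{g,p}$, with all heights bounded. For a $g$-invariant $m\in\Lambda_\tau^*$, the integral divisor $\sum_vm(n_0v)D_v$ has degree zero on the curve. Summing its ages gives $n_0\,m(a+p-p')/r\in\ZZ$. Since $r$ is large, $p'=\bar a+p$.

So for a maximal cone $\tau$ over $B^k$, the $\vt_p$ with $p\notin\tau$ span an ideal. The quotient is graded by $\Lambda_\tau\cap\tau$, with pieces of dimension one. Take a graded prime that avoids the monomials of one maximal cone of $\Sigma$ in $\tau$. The curves of walls inside $\tau$ have $L_a\cdot C=0$, so by Lemma \ref{lem:wall} the prime also avoids the monomials of the adjacent cones. Hence it is zero, and the quotient is the monoid algebra of $\tau$. Thus $\mathrm{Spec}\,\widetilde A$ is a union of toric varieties. The stabilizer of $\tau$ acts on the corresponding torus by permuting coordinates.

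Since $f$ and $gf$ act in the same way on $\widetilde N_g$, this module is supported on the fixed locus of $g$. The components of that locus of dimension $3\ell(g)+1$ are the fixed subtori for the maximal $g$-stable cones $\tau$. On such a subtorus, $\widetilde N_g$ is graded by the character lattice with pieces of dimension at most one. So it has rank at most one. The conjugates of $g$ that fix the generic point are those with the same orbits on $\{1,\dots,k\}$, and the stabilizer of that point permutes them transitively. Hence the invariants have length at most one.
\end{proof}

\subsection{The quantum differential equations}

Choose orbit sums $\phi_i=\sum_{a\in O_i}\vt_a$, for $i=1,\dots,m$, which generate $(\widetilde A^0)^G$ and have bounded positive height. Include the orbits of all the points $n_0v$. Let $s_i$ be the coordinate dual to $\phi_i$. It has degree $1-\hgt(\phi_i)/r>0$, so the quantum product at $\sum s_i\phi_i$ is polynomial in $s$. Give $s_i$ the height $-\hgt(\phi_i)$, and give $z$ degree $1$ and height $0$. Put
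\[
\cL=H\otimes F[s,z],\qquad\cI=I\otimes F[s,z],\qquad\cM=\cL[z^{-1}].
\]
These modules are defined over $\cO$. By the WDVV and divisor equations, the operators
\[
x_i=z\partial_{s_i}+\phi_i\circ,\qquad\nabla_\theta=\theta+z^{-1}L\circ,\qquad\nabla_{\theta_a}=\theta_a+z^{-1}L_a\circ
\]
commute. So $\cL$ is a module over the Weyl algebra $\cW=F[z]\langle x,s\rangle$.

We regard the $x_i$ as coordinates on $\mathbb A^m=\mathrm{Spec}\,P$, where $P=F[x]$. Then $s_i$ is the operator $-z\partial/\partial x_i$. Let $\cW_j$ be the set of operators of degree at most $j$ in $(s,z)$. The \emph{symbol} of $\sum s_i\eta_i+f+zf'\in\cW_1$ is $(\eta_i)$.

In degrees close to $\age(g)$, the $[g]$-sector of $\cL$ does not involve $s$ or $z$, and $x_i$ acts there by the small quantum product. This gives a $P$-linear map $N\to\cL$. By Nakayama's lemma over $\cO$,
\begin{equation}\label{eq:gen}
\cI=F[s,z]\cdot N_+.
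\end{equation}

\begin{lem}\label{lem:classical}
The map $N[z]\to\cL$ is injective. Suppose that $p\in\Pi_g$ has bounded height and lies in a cone of $\Sigma^g$ together with $v$. Then at $q=0$, after summing over the $G$-orbit of $(g,p,v)$,
\begin{equation}\label{eq:star}
\vt_{g,p+\rho_v}+\sum_i\sum_{a\in O_i}a_v\,s_i\,\vt_a\vt_{g,p}+z\,p_v\,\vt_{g,p}=D_v\cdot\one_{g,p}.
\end{equation}
\end{lem}

\begin{proof}
It suffices to work at $q=0$. Then all maps are constant, and we may restrict to a neighbourhood of a point stratum. It belongs to a maximal cone $\sigma$ of $\Sigma^g$. The only monodromies that occur lie in the abelian group generated by the toroidal stabilizer and a lift of $g$.

The $I$-function of a linear quotient by an abelian group is given in \cite{CCIT}. For our parameters its mirror map is trivial, since the heights are bounded. It shows that restriction, followed by the fundamental solution, sends each $\vt_{g,p}$ supported at this point to
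\begin{gather*}
I_p=\sum_{(n_a)}\ \prod_a\frac{s_a^{n_a}}{n_a!\,z^{n_a}}\;\Gamma\Big(p+\sum n_aa\Big),\\
\Gamma(p)=\prod_{v\in\sigma}\ \prod_{0\le j<\lfloor p_v\rfloor}\big(-z(\langle p_v\rangle+j)\big)\;\one_{g,\langle p\rangle}.
\end{gather*}
Here $a$ runs over the points of the orbits $O_i$ that lie in $\sigma$, and $s_a=s_i$. Each orbit has at most one such point, and these points generate the monoid of lattice points of $\sigma$.

We have $z\partial_{s_a}I_p=I_{p+a}$ and $\Gamma(p+\rho_v)=-zp_v\Gamma(p)$. This proves \eqref{eq:star} after restriction. For fixed $\langle p\rangle$, the coefficients of the different $I_p$ differ by linearly independent polynomials in $\sum n_aa$. So the $I_p$ are linearly independent over $\C[z]$, which proves injectivity.

The two sides of \eqref{eq:star} agree at $s=z=0$. By degree, their difference is a combination of the $s_i$ and $z$ with coefficients in $N$ of bounded height. Such an element is detected by the restrictions.
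\end{proof}

For each colour $c$, let $x_{(c)}$ be the sum of those $x_i$ for which $O_i$ consists of points $n_0v$ with $v$ of colour $c$. By Nakayama's lemma, $N$ is finite over $F[x_{(0)},\dots,x_{(3k)}]$. So the charts $U_c=\{x_{(c)}\ne0\}$ cover the support of $\cL$ away from the origin. On $\cL/\cI=V\otimes F[s,z]$ the operator $x_i$ acts as $z\partial_{s_i}$, so it is locally nilpotent there. Hence
\[
\cL=\cI=\cW N\qquad\text{on each }U_c .
\]
From now on, a \emph{section} means a section over $\mathbb A^m\setminus0$. In the next lemma, the part of $\cW_1\one$ of degree $1+j/r$ is given height $j$.

\begin{lem}\label{lem:first}
\begin{enumerate}
\item In positive heights, the symbol gives an exact sequence of $P$-modules
\[
0\to A\oplus zA\to\cW_1\one\to A^m/\Der_F(A)\to0.
\]
\item Let $\xi\in\cW_1$ be an operator on $U_c$ such that $\xi\one$ vanishes at the generic points of $\mathrm{Spec}\,A$. Then $\xi\one=0$ and $\xi N\subset zN$.
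\item There is a bounded $n_2$ such that every homogeneous section of $N$ or of $\cW_1\one$ of height at least $n_2$ comes from an element of that module.
\end{enumerate}
\end{lem}

\begin{proof}
Work over $\kappa[[\varpi]]$. Call $\xi\in\cW_1$ a \emph{relation} if $\xi\one=0$. Taking commutators with the ideal of $A$ shows that the symbol of a relation is a derivation of $A$. We claim that the derivations of positive height are generated by symbols of relations of bounded height.

Let $\mu$ be a piecewise linear function on the star of a lattice point $p\ne0$. It defines a derivation $\vt_p\partial_\mu:\vt_a\mapsto\mu(a)\vt_a\vt_p$ of $\widetilde A^0$. Let $\Theta$ be spanned by the orbit sums of those $\vt_p\partial_\mu$ for which $\sum\mu(\rho_v)D_v$ has zero class on the closed stratum of $p$. This module is independent of $r$. By \eqref{eq:star}, its generators are symbols of relations at $q=0$. These relations lift, because in their degrees $\cW_1$ surjects onto the free module $\cI$. By Nakayama's lemma, it remains to show that every derivation $\eta$ of positive height reduces to an element of $\Theta$.

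The components of $\mathrm{Spec}\,A/\varpi$ are toric, and each of their toric divisors lies in two components. So the reduction of $\eta$ is logarithmic on each component, and it has the form $\sum\vt_p\partial_{\mu_p}$.

Let $\sigma$ be as in Lemma \ref{lem:wall}. Its stabilizer is trivial, so $\eta$ lifts to the completed local ring of $\widetilde A$ at the generic point of the corresponding stratum of the special fibre. Put $u_\pm=\vt_{a_\pm}$. This local ring is a smoothing of a node, with equation $u_+u_-=\varpi^nu_0$. Here $n\geq1$, and $u_0$ is a unit that reduces to a multiple of $\vt_b$. Write
\[
\eta(u_\pm)=f_\pm u_\pm+\varpi f'_\pm,\qquad\eta(u_0)=f_0u_0 .
\]
Differentiating the equation gives $\varpi^{n-1}(f_++f_--f_0)\in(u_+,u_-)$. But $\varpi^{n-1}\notin(u_+,u_-)$. So $f_++f_--f_0$ vanishes in the residue field. This means that for every $p\in\sigma$,
\[
0=\mu_p(a_+)+\mu_p(a_-)-\mu_p(b)=\sum_v\mu_p(\rho_v)\,D_v\cdot C.
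\]
By Lemma \ref{lem:inertia}, these curves $C$ span $H_2$ of the closed stratum of $p$. This proves the claim.

Part (1) follows from the claim and Lemma \ref{lem:classical}. The outer terms of the sequence are torsion-free, which gives $\xi\one=0$ in (2). By the claim, $\xi$ is then a combination of relations $\xi'$ of bounded height, plus an operator whose coefficients vanish in $A$. The latter kills $N$. For a generator $e$ of $N$ we have $\xi'e\equiv e\circ(\xi'\one)=0$ modulo $z$, and $\xi'e/z$ lies in $N$ by degree. Since $[\xi',P]\subset zP$, this gives $\xi' N\subset zN$.

The modules $N$ and $A^m/\Der(A)$ are, in positive heights, flat deformations of modules independent of $r$. So (3) follows from the semicontinuity of Castelnuovo-Mumford regularity.
\end{proof}

\subsection{Extension across the origin}

The theory of $\Sym^kX$ is the quotient $\cL/\cI$, which is supported at $x=0$. The next lemma lets us recover it from the charts $U_c$. Call a homogeneous element or section \emph{small} if its degree is bounded and its height is congruent modulo $r$ to a bounded non-negative integer.

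\begin{lem}\label{lem:origin}
\begin{enumerate}
\item A small element of $\cL/z\cL$ or of $\cL$ that vanishes on every $U_c$ is zero.
\item Let $u$ be a small section of $\cL$. Suppose that $x^\gamma u\in\cL$ for all monomials $x^\gamma$ in the $x_{(c)}$ of some bounded degree. Then $u\in\cL$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that the Koszul complex of the $x_{(c)}$ has $H^0=H^1=0$ in small degrees, both on $\cL/z\cL$ and on $\cL$. By filtering and semicontinuity, we may set $q=s=z=0$.

The space $H$ is then graded by the vector $(p_c)\in(\mathbb R/\ZZ)^{3k+1}$ of coordinates of $p$, indexed by colour. The operator $x_{(c)}$ adds $\epsilon=n_0/r$ to $p_c$, and it is an isomorphism if $0<p_c<1-\epsilon$. If $p\ne0$ is small, such a colour exists; otherwise its height would be congruent to a bounded negative integer. So the Koszul complex starting in this multidegree is acyclic. For $p=0$, exactness in the first two places is \eqref{eq:pure}.

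Next we bound the dimension of the joint generalized kernel of the $x_{(c)}$ on $H\otimes F(s)$, at $z=0$. By semicontinuity we may set $q=0$, take $s_i=1$ for the orbits of the $n_0v$, and take $s_i=0$ otherwise. Then \eqref{eq:star} says that $x_{(c)}^{1/\epsilon}+\epsilon x_{(c)}$ is cup product with a divisor class. So $x_{(c)}^{3k+2}=0$ on the generalized kernel. Moreover, $H$ has a bounded number of generators over the ring generated by the $x_{(c)}$. So the dimension is bounded.

An element of $\cL/z\cL$ that vanishes on all $U_c$ is therefore killed by bounded powers of the $x_{(c)}$. If it is small, then $H^0=0$ forces it to vanish. This proves (1). Part (2) follows from (1) and $H^1=0$, by descending induction on the degree of $x^\gamma$.
\end{proof}

\section{The quantum connection along arbitrary derivations}\label{sec:conn}

Let $\Der(F/\C)$ be the space of all $\C$-linear derivations of $F$. No continuity is assumed.

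\subsection{Generic points}

Let $\Xi_g\subset\mathbb A^m$ be the support of $N_{[g]}$. Let $\cM^{\rm gen}$ be the sum over $[g]$ of the stalks of $\cM_{[g]}\otimes F(z)$ at the generic points of $\Xi_g$. We identify left and right $D$-modules on $\mathbb A^m$ by means of the standard volume form.

\begin{lem}\label{lem:generic}
At each generic point of $\Xi_g$, the $D$-module $\cM_{[g]}$ is the direct image of a connection of rank one. An element $e\in N_{[g]}$ corresponds to an expression $e^{w/z}\omega_e$. Here $w$ is a rational function on $\Xi_g$, homogeneous of degree one, and $\omega_e$ is a form of top degree whose square is rational.

Differentiating these expressions defines a flat Gauss-Manin connection $\nabla^{\rm GM}_\delta$ on $\cM^{\rm gen}$, for $\delta\in\Der(F/\C)$. It agrees with $\nabla_\theta$ and with the $\nabla_{\theta_a}$.
\end{lem}

Explicitly, let $\bar D=\delta+\sum\eta_i\partial/\partial x_i$, and put
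\begin{equation}\label{eq:lie}
\Lie_{\bar D}=\nabla^{\rm GM}_\delta-z^{-1}\sum s_i\eta_i .
\end{equation}
The operator $\nabla_\delta^{\rm GM}$ commutes with $x$, $s$ and $z$. When $\bar D$ is tangent to $\Xi_g$, the operator $\Lie_{\bar D}$ acts on $e^{w/z}\omega_e$ as the Lie derivative.

\begin{proof}
If $\sum s_in_i\in N+zN$ with $n_i\in N_{[g]}$, then $(n_i)$ is a vector field tangent to $\Xi_g$ with values in $N_{[g]}$. When $p$ is interior to a maximal cone of $\Sigma^g$, the right side of \eqref{eq:star} vanishes. These equations lift to $\cO$ by \eqref{eq:gen}. At $q=0$ their symbols span a module whose multiplicity is $\dim\Xi_g$ times that of $N_{[g]}$. Over $F$ the multiplicity is at least as large, so the symbols span all tangent vector fields at the generic points.

By Kashiwara's equivalence and Lemma \ref{lem:rank}, the module is therefore generically the direct image of a connection of rank one. Its connection form is $\alpha+\beta/z$, with $\alpha$ and $\beta$ closed. The form $\beta$ is homogeneous of degree one, so $\beta=dw$ by Euler's identity.

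The pairing on $I$ is perfect and flat. So it identifies the dual of the $D$-module $\cI[z^{-1}]$ in the variables $s$ with the same module at $-z$. Duality commutes with the Fourier transform up to sign, and with closed embeddings \cite{HTT}. Hence the dual of the connection $\alpha+\beta/z$ is $\alpha-\beta/z$. The isomorphism is a rational function $f$ with $2\alpha=d\log f$. We define $\omega_e$ by multiplying the reference volume form by $\sqrt f$.

The Gauss-Manin connection preserves this duality by construction. So does $\nabla_\theta$, because it preserves the pairing. The difference $\nabla_\theta-\nabla_\theta^{\rm GM}$ is an endomorphism of degree zero of a connection of rank one. It is thus a scalar in $F$, and duality shows that twice this scalar is zero. The same argument applies to $\theta_a$.
\end{proof}

\subsection{Descent to the constants}

Let $\bt\in H$ be a formal parameter of the big quantum product. Parallel transport in $\bt$ identifies the big quantum $D$-module with $\cM[[\bt]]$. Let $\cL_\bt$ be the image of $H\otimes F[s,z][[\bt]]$, and let $\cJ=\one+\bt/z+\cdots$ be the image of the unit. Then
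\[
\cL_\bt=\cW^{\rm big}\cJ,\qquad\cW^{\rm big}=\cW[[\bt]]\langle z\partial_\bt\rangle,\qquad z\nabla_\theta\cJ\in\cL_\bt.
\]
The leading coefficients in $\bt$ of elements of $\cL_\bt$ are exactly the elements of $\cL$. Localizations and completions below are taken order by order in $\bt$.

On a chart $U=U_c$, call an operator $\nabla$ on $\cM$ an \emph{admissible lift} of $\delta$ if it has the following properties.
\begin{itemize}
\item It satisfies the Leibniz rule for $\delta$ and commutes with $x$, $s$ and $z$.
\item It induces $\nabla_\delta^{\rm GM}$ on $\cM^{\rm gen}$.
\item It has the form $D+\xi/z$, with $\xi\in\cW_1$, $D\one=0$ and $DN\subset N$.
\end{itemize}

\begin{prop}\label{prop:local}
Every $\delta\in\Der(F/\C)$ has a unique admissible lift $\nabla_\delta$ on $U$. The map $\delta\mapsto\nabla_\delta$ is $F$-linear and preserves brackets. Moreover $z\nabla_\delta\cJ\in\cL_\bt$ on $U$.
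\end{prop}

\begin{proof}
By Lemma \ref{lem:first}(2), the difference of two admissible lifts maps $N$ into $N$. It vanishes generically, so it vanishes on $N$ by purity, and hence on $\cM$. Linear combinations and brackets of admissible lifts are admissible. So only existence and the last claim need proof.

\emph{Step 1: the derivations $\theta$ and $\theta_a$.} The element $x_{(c)}L$ lies in $\cI$. By \eqref{eq:gen} and its degree,
\begin{equation}\label{eq:key}
x_{(c)}L=\xi'\one\qquad\text{for some }\xi'\in\cW_1 .
\end{equation}
Put $\xi=x_{(c)}^{-1}\xi'$ and $D=\nabla_\theta-\xi/z$. Then $D\one=0$. For a generator $e$ of $N$, associativity shows that $x_{(c)}(L\circ e)-\xi'e$ is divisible by $z$. The quotient lies in $N$ by degree. So $\nabla_\theta$ is admissible, and the same argument applies to $\nabla_{\theta_a}$.

After subtracting a combination of the $\theta_a$, we may now assume that $\delta$ kills $\kappa$. This is the field of constants of $\theta$.

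We keep the notation $D$ and $\xi=\sum s_i\eta_i+f_0+zf_1$ for the operators attached to $\theta$. The operator $D$ induces the derivation $\bar D=\theta+\sum\eta_i\partial/\partial x_i$ of $\cO(U)$. It preserves each of the finitely generated $\cO(U)$-modules $\cW_jN$.

\emph{Step 2: a formal lift.} Let $\mathfrak p$ be a prime of $\cO(U)$ that is stable under $\bar D$. Its residue field is a differential extension of $(F,\theta)$. Embed it in a differentially closed field $F'$, with constants $\kappa'$. Since $F$ and $\kappa'$ are linearly disjoint over $\kappa$, we can extend $\delta$ to a derivation of $F'$ that kills $\kappa'$.

Let $\widehat P$ be the completion of $\cO(U)\otimes F'$ at the tautological $F'$-point. It is faithfully flat over $\cO(U)_{\mathfrak p}$, and $\bar D$ preserves its maximal ideal. Denote base change to $\widehat P$ by a hat.

Linear differential equations are solvable in $F'$. Apply this modulo each power of the maximal ideal. We find that $D$ is surjective on every finitely generated $\widehat P$-module on which it acts, and that such a module is the completed base change to $F'$ of its space of horizontal elements. Let $D'$ act by $\delta$ on $F'$ and by zero on horizontal elements. This defines $D'$ compatibly on $\widehat P$, $\widehat\cW$ and $\widehat\cM$. It kills $\one$ and preserves $\widehat N$. Write $\bar D'$ for its action on $\widehat P$.

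Choose $f\in\widehat P$ and a unit $u\in\widehat P$ with $\bar Df=f_0$ and $\bar Du=f_1u$. Put $E=ue^{f/z}$. By \eqref{eq:lie} and Lemma \ref{lem:generic}, we have $D=E\Lie_{\bar D}E^{-1}$ generically. We claim that also
\begin{equation}\label{eq:Dprime}
D'=E\Lie_{\bar D'}E^{-1}\qquad\text{generically.}
\end{equation}
Choose horizontal coordinates $x'$ on $\widehat P$. Both sides commute with $x'$ and with the operators $zE\Lie_{\partial/\partial x'}E^{-1}$, which are horizontal. So they induce the same derivation of $\widehat\cW$. Now let $e\in\widehat N$ be horizontal. On each formal branch of $\Xi_g$ where $e\ne0$, both $w-f$ and $u^{-2}\omega_e^2$ are horizontal. They are therefore defined over $\kappa'$, as is the branch, and $\bar D'$ kills them. So both sides of \eqref{eq:Dprime} kill $e$. Such elements generate $\widehat\cM$, and the claim follows.

Expanding \eqref{eq:Dprime} gives $\widehat\xi\in\widehat\cW_1$ such that $\widehat\nabla=D'+\widehat\xi/z$ is an admissible lift of $\delta$ on $\widehat\cM$.

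\emph{Step 3: the big quantum product.} We show that $zD'\cJ\in\widehat\cL_\bt$. Take a basis of $H$ containing generators $e_j$ of $N$. Give the coordinates $t_j$ of the $e_j$ weight one, and give the other coordinates weight two.

Since $DN\subset N$, some invertible matrix over $\widehat P$ transforms the $e_j$ into horizontal generators $e_j'$. Make the corresponding linear substitution of the $t_j$ in $\cJ$. Let $\mathcal U$ denote any composite of this substitution with operators of the form
\begin{equation}\label{eq:flow}
\exp\big(\bt^\alpha\,\zeta\,\partial_{t_j}\big),\qquad\zeta\in\widehat\cW,\quad\mathrm{wt}(\bt^\alpha)\ge2 .
\end{equation}
Then $\mathcal U$ normalizes $\widehat\cW^{\rm big}$. The operators $\mathcal U^{-1}[D,\mathcal U]$ and $\mathcal U^{-1}[D',\mathcal U]$ lie in $z^{-1}\widehat\cW^{\rm big}$. The leading coefficients of elements of $\mathcal U\widehat\cL_\bt$ still lie in $\widehat\cL$.

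After the substitution, $D\,\mathcal U\cJ$ vanishes in weights $0$ and $1$. Suppose that it vanishes in all weights less than $n$, where $n\ge2$. It lies in $z^{-1}\mathcal U\widehat\cL_\bt$, so its part of weight $n$ is $z^{-1}\sum\bt^\alpha v_\alpha$ with $v_\alpha\in\widehat\cL$. Since $D$ is surjective on $\widehat\cL$, we can solve
\[
D\Big(\sum_j\zeta_{\alpha j}e'_j\Big)=-v_\alpha,\qquad\zeta_{\alpha j}\in\widehat\cW .
\]
Applying the corresponding operators \eqref{eq:flow} removes the part of weight $n$.

So we may assume that $D\,\mathcal U\cJ=0$, to any given order. Then $D'\mathcal U\cJ=0$ by the definition of $D'$. This gives $D'\cJ=-\mathcal U^{-1}[D',\mathcal U]\cJ\in z^{-1}\widehat\cL_\bt$.

\emph{Step 4: from formal to algebraic.} If a finitely generated $\cO(U)$-module has an action of $D$, its associated primes are stable under $\bar D$ \cite{Sei}. So an element of such a module is zero if it vanishes in all the completions of Step 2.

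Let $M'\subset\cM^{\rm gen}$ be the $\cO(U)$-module spanned by $\cW_1N$ and by $z\nabla^{\rm GM}_{\delta'}N$ for all $\delta'\in\Der(F/\C)$. It is finitely generated, because $\delta'$ enters only through its values on finitely many elements of $F$. It is stable under $D$, because
\[
[D,\nabla_{\delta'}^{\rm GM}]=\nabla^{\rm GM}_{[\theta,\delta']}+\delta'(\xi)/z .
\]
Apply the vanishing criterion to $M'/\cW_1\one$. This gives $z\nabla^{\rm GM}_\delta\one=\xi_\delta\one$ with $\xi_\delta\in\cW_1$ on $U$. By Lemma \ref{lem:first}(2) and flat base change, $\xi_\delta-\widehat\xi$ maps $\widehat N$ into $z\widehat N$. Applying the criterion to $M'/zN$, we get
\[
\nabla^{\rm GM}_\delta e_j=\xi_\delta e_j/z+n_j,\qquad n_j\in N .
\]
Define $\nabla_\delta e_j\in\cM$ by this formula, and extend by the Leibniz rule. By the purity of $N$, this agrees with $\widehat\nabla$ in every completion. The criterion applies to $\cM$, which is a union of finitely generated $D$-stable submodules. So $\nabla_\delta$ is well defined, and it is admissible.

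Finally, the first obstruction in $\bt$ to $z\nabla_\delta\cJ\in\cL_\bt$ has coefficients in $\cM/\cL$. It vanishes by Step 3 and the same criterion.
\end{proof}

\subsection{The connection for symmetric powers}

Let $J(\bt)=z\one+\bt+O(z^{-1})$ be the image of $z\cJ$ in $V\otimes F[z^{\pm1}][[\bt]]$. It is the $J$-function of the genus zero GW classes of $\Sym^kX$, with $\psi$-classes taken from $\Mb_{0,n}$. Let $T_J$ be the span of its first derivatives over $F[z][[\bt]]$. This is the image of $\cL_\bt$. Note that the part of $V$ of degree one is $H^2(X)$.

By an \emph{extension} of a quantum connection we mean an $F$-linear, bracket-preserving assignment $\delta\mapsto\nabla_\delta=\delta+\mathsf a_\delta(z)$, defined on $\Der(F/\C)$. We require it to be homogeneous of degree zero and to agree with the quantum connection on $\theta$ and the $\theta_a$.

\begin{thm}\label{thm:conn}
The quantum connection on $V$ has an extension that preserves the sectors $[g]$ and has the following properties.
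\begin{enumerate}
\item $\mathsf a_\delta(z)=z^{-1}(\lambda_\delta\circ)+O(1)$, with $\lambda_\delta\in H^2(X)\otimes F$.
\item $\nabla_\delta J\in T_J$, up to order $3k$ in $\bt$.
\item The kernel of $\delta\mapsto\lambda_\delta$ is $\Der(F/K)$, for an algebraically closed subfield $K$ of transcendence degree $h$.
\end{enumerate}
\end{thm}

\begin{proof}
By uniqueness, the operators of Proposition \ref{prop:local} glue and are homogeneous. Let $x^\gamma$ be a monomial in the $x_{(c)}$ of large bounded degree. By Lemma \ref{lem:first}(3), we have $x^\gamma z\nabla_\delta\one=\xi_\gamma\one$ for a global $\xi_\gamma\in\cW_1$. For a generator $e$ of $N$ or $N_+$, Lemma \ref{lem:first}(2) shows that $x^\gamma\nabla_\delta e-\xi_\gamma e/z$ is a section of $N$. It therefore lies in $N$. Now Lemma \ref{lem:origin}(2) gives $z\nabla_\delta e\in\cL$. If $u\in\cL$ has bounded degree and height zero, then bounded powers of the $x_{(c)}$ move it into $\cI=\cW N_+$. So $z\nabla_\delta u\in\cL$, by the same lemma.

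Small elements of positive height lie in $\cI$, because $V$ has height zero and the $s_i$ have negative height. So $z\nabla_\delta$ maps the generators of $N_+$ into $\cI$, and hence it preserves the small elements of $\cI$. It induces an operator on the part of $\cL/\cI$ of height zero, which in bounded degrees is $V\otimes F[z]$. This is the required extension.

(1) On $U_c$, the operator $z\nabla_\delta$ is congruent to $\xi_\delta$ modulo $z$. So it is congruent to quantum multiplication by $z\nabla_\delta\one$. Apply Lemma \ref{lem:origin}(1).

(2) Restrict $\bt$ to classes of height zero; these surject onto $V$. The first obstruction to $z\nabla_\delta\cJ\in\cL_\bt$ has coefficients in $z^{-n}\cL/\cL$. They are small, $n$ is bounded, and they vanish on all $U_c$. So they are zero by Lemma \ref{lem:origin}(1).

(3) We claim that $\lambda_\delta=0$ if and only if $\delta$ lifts to a graded derivation of $A$.

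If $\lambda_\delta=0$, then $z\nabla_\delta\one\in\cI+zF\one$. So $z\nabla_\delta\one=\xi\one$ for a global homogeneous $\xi\in\cW_1$. The operator $\nabla_\delta-\xi/z$ kills $\one$ and normalizes $P$, so it induces the required derivation.

Conversely, suppose that a graded derivation $\bar D$ of $P$ lifts $\delta$ and preserves the ideal of $A$. The element $z\nabla_\delta\one-\sum s_i\eta_i\one$ is congruent to $z\nabla_\delta\one$ modulo $\cI$. By Lemma \ref{lem:generic} its symbol vanishes generically, so it is a section of $A\oplus zA$ by Lemma \ref{lem:first}(1). Its first component has height $r$, so this component lies in $N_+\subset\cI$. By Lemma \ref{lem:origin}(1), $\lambda_\delta=0$. This proves the claim.

The ideal of $A$ is an $F$-point of a Hilbert scheme, on which the connected group of graded automorphisms of $P$ acts. A derivation $\delta$ lifts exactly when the derivative of this point is tangent to its orbit. Consider the smallest invariant subvariety defined over $\C$ that contains the point. By Rosenlicht's theorem, an invariant open subset of it has a smooth geometric quotient. By minimality, our point lies in that subset. Let $K$ be the algebraic closure of the field of definition of its image. Then $\delta$ lifts exactly when it kills $K$. Since $\lambda_{\theta_a}=L_a$, the map $\lambda$ is surjective, and $K$ has transcendence degree $h$.
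\end{proof}

\section{Symmetric powers and higher genus modularity}\label{sec:genus}

\subsection{Hurwitz correspondences}

The sector of $H^*_{\rm CR}(\Sym^kX)$ of cycle type $\mu=(\mu_1,\dots,\mu_\ell)$ is the part of $H^*(X)^{\otimes\ell}$ invariant under $\mathrm{Aut}\,\mu$. The genus zero GW classes of $\Sym^kX$ are obtained from $\Omega$ as follows. Take the space $\mathrm{Hur}$ of admissible covers of degree $k$ of genus zero curves, with all preimages of the markings marked. Pull back the product of the classes $\Omega$ of the components of the source, and push forward to $\Mb_{0,n}$.

This is the comparison of Costello \cite{Cos}, in the form of Herr and Wise \cite[Section 3]{HW}. They express the space of stable maps to $\Sym^kX$, with its obstruction theory, as the base change of the space of stable maps to $X$ along a proper map $\widetilde{\mathfrak M}\to\mathfrak M$. Here $\mathfrak M$ is the stack of prestable curves and $\widetilde{\mathfrak M}$ is a smooth stack of covers. The induced map $\widetilde{\mathfrak M}\to\mathrm{Hur}\times_{\Mb}\mathfrak M$ is proper and birational, and $\mathfrak M\to\Mb$ is flat. So the description follows from their push-forward theorem.

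We need two consequences.
\begin{itemize}
\item[(S1)] On the sector $\mu$, quantum multiplication by $L_a$ is $\sum_i\mu_i(L_a\circ)_i$, where the subscript indicates the $i$-th factor.
\item[(S2)] For $\rr\in\Lie\cG(F)$, let $\rr^{[k]}(z)$ act on the sector $\mu$ as $\sum_i\rr(z/\mu_i)_i$. The first order variation of $\Omega$ by $\rr.\Omega$ changes $J$ by $\rr^{[k]}(-z)J$ modulo $T_J$.
\end{itemize}

For (S1), the covers involved are disjoint unions of cyclic covers, and $L_a$ can be inserted on any sheet.

For (S2), consider the three kinds of terms in the derivative of \eqref{eq:feynman}. At a point of ramification order $\mu_i$, the $\psi$-class of the source is $\psi/\mu_i$. The smoothing parameter of a node of the target is the $\mu_i$-th power of that of a node above it, so the boundary divisors are also divided by $\mu_i$. The sum of $2g_v-2+n_v$ over the source is $k(n-2)$. Hence the leg, edge and scalar terms of $\rr.\Omega$ become those of the Givental action of $\rr^{[k]}$. That action moves the Lagrangian cone, which contains $J(-z)$, by the linear map $\rr^{[k]}(z)$ \cite{Giv,FSZ}.

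\subsection{Comparison of extensions}

\begin{lem}\label{lem:unique}
Suppose that two extensions of the quantum connection, on $V$ or on $H^{\rm ev}(X)$, have the same polar part in $z$. Then their difference $\mathsf d_\delta$ is independent of $z$. It commutes with every $L_a\circ$ and with cup product by $L$.
\end{lem}

\begin{proof}
Flatness gives $[\nabla_\theta,\mathsf d_\delta]=\mathsf d_{[\theta,\delta]}$. So the $F$-span $\mathcal E$ of the $\mathsf d_\delta$ is stable under $\nabla_\theta$. It consists of operators $\sum_{j\ge0}\mathsf d_jz^j$, with $\mathsf d_j$ of degree $-j$.

The limit of the subspace $\mathcal E$ at $q=0$ is stable under $z^{-1}\mathrm{ad}\,L$. The hard Lefschetz theorem holds on both spaces, so $(\mathrm{ad}\,L)^{2j}$ is injective in degree $-j$. A nonzero term with $j>0$ would therefore produce a pole. Hence the limit consists of operators that are independent of $z$ and commute with $L$.

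So $\nabla_\theta$ has zero residue on $\mathcal E$, and $\mathcal E$ has a basis of flat sections that are regular at $q=0$. Solving the flatness equation recursively shows that their coefficients of positive order in $q$ contain only negative powers of $z$. These coefficients must vanish. So $\mathcal E$ is spanned by its limit. Finally, $[\nabla_{\theta_a},\mathsf d_\delta]=\mathsf d_{[\theta_a,\delta]}$ has no pole, so $\mathsf d_\delta$ commutes with $L_a\circ$.
\end{proof}

By Lemma \ref{lem:inertia}, $H$ has only even cohomology. So the sector of $V$ belonging to a $k$-cycle is $H^{\rm ev}(X)$. Restrict the extension of Theorem \ref{thm:conn} to this sector, and replace $z$ by $kz$. By (S1), we get an extension $\delta+\mathsf b_\delta(z)$ of the quantum connection of $X$, with polar part $z^{-1}\lambda_\delta\circ$.

The adjoint $\delta-\mathsf b_\delta(-z)^*$ is another such extension. Since $H^2(X)$ generates $H^{\rm ev}(X)$, Lemma \ref{lem:unique} shows that the two differ by a scalar 1-form, which is closed. Subtract half of this form from the extension on all of $V$. Theorem \ref{thm:conn} remains true, and $\mathsf b_\delta$ now preserves the pairing. Hence
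\[
\rr_\delta(z):=-\mathsf b_\delta(-z)\in\Lie\cG(F)\qquad\text{for }\delta\in\Der(F/K).
\]

\subsection{The anomaly equation in bounded genus}

\begin{prop}\label{prop:hae}
Let $\delta\in\Der(F/K)$. If $2g+2\le k$ and $n\le k$, then $\delta\Omega_{g,n}=(\rr_\delta.\Omega)_{g,n}$.
\end{prop}

\begin{proof}
Put $\Omega'=\delta\Omega-\rr_\delta.\Omega$. The Givental action preserves the unit axiom \cite{PPZ}. So inserting $\one$ in $\Omega'$ is pullback along the forgetful map, and $\Omega'_{0,3}(\one,\cdot,\cdot)=0$. The class $\Omega'_{g,n}(\alpha_1,\dots,\alpha_n)$ has degree $3g-3+\sum\deg\alpha_i$. In particular $\Omega'_{1,1}(\one)$ has degree zero, and it vanishes because the leg term cancels the scalar term. By dimension, it remains to treat the top-degree classes $\Omega'_{g,n}(L_{a_1},\dots,L_{a_n})$.

Extend $\mathsf b_\delta$ by zero on $H^3(X)$. The operators $\delta+\sum_i\mathsf b_\delta(z/\mu_i)_i$ commute with monodromy and preserve the pairing. By (S1), they define a second extension on $V$ with the same polar part as the first. Let $\mathsf d$ be the first extension minus the second, evaluated at $\delta$. Lemma \ref{lem:unique} applies to $\mathsf d$. It preserves sectors and degrees, and it vanishes on the sector of $k$-cycles.

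Let $\one_{(2)}$ and $\one_{(k)}$ be the units of the sectors of transpositions and of $k$-cycles. There are scalars $\varphi$ and $\varphi'$ with
\[
\mathsf d\one=\varphi\one,\qquad\mathsf dL_a=\varphi L_a,\qquad\mathsf d\one_{(2)}=(\varphi+\varphi')\one_{(2)}.
\]
Take $\bt=\varepsilon\one_{(2)}+\sum t_aL_a$. Let $J'=O(z^{-1})$ be the variation of $J$ induced by $\Omega'$. By Theorem \ref{thm:conn}(2) and (S2), we have $J'+\mathsf dJ\in T_J$. An element of $T_J$ is determined by its terms of non-negative degree in $z$. Therefore
\begin{equation}\label{eq:J}
J'+\mathsf dJ=\varphi J+\varphi'\,\varepsilon\partial_\varepsilon J\qquad\text{up to order }3k.
\end{equation}

Consider first the coefficient of $\varepsilon^2$ in the untwisted sector, at $t_a=0$. The covers involved have genus zero and each component has at most two non-unit insertions, so $J'$ does not contribute. The coefficient of $J$ is a positive multiple of $\Delta/z$, where $\Delta$ is the sum of the big diagonals. So $\mathsf d\Delta=(\varphi+2\varphi')\Delta$. But $L^{3k-3}\Delta$ is a nonzero multiple of $L^{3k}$, on which $\mathsf d$ acts by $\varphi$. Hence $\varphi'=0$.

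Next consider the coefficient of $\varepsilon^{k-1}$ in the sector of $k$-cycles, at $t_a=0$. The covers have genus zero and at most one non-unit insertion, so again $J'$ does not contribute. The coefficient of $J$ is a positive Hurwitz number times $z^{2-k}\one_{(k)}$. Hence $\varphi=0$.

Now \eqref{eq:J} says that $J'$ has no component in the sector of $k$-cycles. Pair it with $\one_{(k)}$, and take the coefficient of $\varepsilon^{2g+k-1}t_{a_1}\cdots t_{a_n}$. This gives
\[
\int_{\mathrm{Hur}}\psi_1^{k-g}\;\mathrm{src}^*\,\Omega'_{g,n}(L_{a_1},\dots,L_{a_n})=0.
\]
Here the covers are totally ramified over the first marking, so they are connected. They have $2g+k-1$ simple branch points and $n$ chosen unramified points. The map $\mathrm{src}$ remembers the source and these $n$ points.

Since $k\ge2g+2$, the map $\mathrm{src}$ is dominant by Riemann-Roch, and its general fibre has dimension $k-g$. The branch morphism is finite. The class $\psi_1$ is nef on the genus zero moduli space, and it is big on every subvariety that meets the interior, because Kapranov's map is an embedding there. So the integral is a positive multiple of the degree of $\Omega'_{g,n}(L_{a_1},\dots,L_{a_n})$. This class therefore vanishes.
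\end{proof}

\subsection{Quasi-modularity for all genera}

\begin{proof}[Proof of Theorem \ref{thm:main}]
So far, $K$ and $\rr_\delta$ depend on $k$. For $\lambda=\sum\lambda^aL_a$, put $\theta_\lambda=\sum\lambda^a\theta_a$. Let $\mathfrak a_j$ be the space of pairs $(\lambda,\rr)\in(H^2(X)\oplus\Lie\cG)\otimes F$ such that $\theta_\lambda\Omega+\rr.\Omega$ vanishes for $g,n\le j$. These finite-dimensional spaces decrease, so they are constant from some $j_0$ on.

Fix $k=2j_0+3$, with its $K$ and $\rr_\delta$, and let $\delta\in\Der(F/K)$. Given $j\geq j_0$, apply Proposition \ref{prop:hae} with a larger value of $k$ to $\delta-\theta_\lambda$, where $\lambda$ is the class $\lambda_\delta$ for that larger value. We get a pair $(\lambda,\rr)$ with $\delta\Omega=\theta_\lambda\Omega+\rr.\Omega$ for $g,n\le j$. It differs from $(0,\rr_\delta)$ by an element of $\mathfrak a_{j_0}=\mathfrak a_j$. Hence
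\begin{equation}\label{eq:all}
\delta\Omega=\rr_\delta.\Omega\qquad\text{for all }g,n\text{ and all }\delta\in\Der(F/K).
\end{equation}

We now trivialize $\nabla=\delta+\mathsf b_\delta$ along $\Der(F/K)$. Let $u_1,\dots,u_h$ be a transcendence basis of $K$, and extend $\partial/\partial u_i$ to a derivation $\partial_i$ of $F$. The bracket with $\partial_i$ preserves $\Der(F/K)$, and the classes $\lambda_{\partial_i}$ form a basis of $H^2(X)\otimes F$. So some Yukawa coupling
\[
\mathsf y=\big(z^3\nabla_{\partial_i}\nabla_{\partial_j}\nabla_{\partial_l}\one,\ \one\big)\in F
\]
is nonzero. For $\delta\in\Der(F/K)$, write $\nabla_\delta\one=c_\delta\one$. Derivatives of $\one$ of order at most two pair to zero with $\one$. So flatness gives $\delta\mathsf y=2c_\delta\mathsf y$.

Thus $\mathsf y^{-1/2}\one$ is horizontal along $\Der(F/K)$. So are its images under products of the $z\nabla_{\partial_i}$, and these span $H^{\rm ev}(X)\otimes F[z]$. The horizontal elements therefore form a graded $K[z]$-form of this module, with a $K[z]$-valued pairing. It is isometric to the standard form over $F$, and hence over the algebraically closed field $K$. We obtain $Q(z)\in\cG(F)$ with
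\[
\nabla_\delta=Q^{-1}\circ\delta\circ Q\qquad\text{for }\delta\in\Der(F/K).
\]

Put $R(z)=Q(-z)$. Then $R^{-1}\delta R=-\rr_\delta$. By \eqref{eq:all}, we have $\delta(R.\Omega)=0$ for every $\delta\in\Der(F/K)$. So $R.\Omega$ has coefficients in $K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Define $\widetilde\Omega(\rho)=\rho^{-1}.(R.\Omega)$ for $\rho\in\cG$. This proves (1) and (3).

For (2), write $Q\nabla_\delta Q^{-1}=\delta+\sum_i\delta(u_i)\Gamma_i(z)$ for all $\delta\in\Der(F/\C)$. By flatness, $\Der(F/K)$ kills the matrices $\Gamma_i$, so they are defined over $K$. Taking $\delta=\theta_a$ gives
\begin{equation}\label{eq:ram}
\theta_aQ=z^{-1}Q\,(L_a\circ)-\sum_i\theta_a(u_i)\,\Gamma_i\,Q .
\end{equation}
Apply the polar part of this equation to $\one$. The residues of the $\Gamma_i$ send $\one$ to a basis of $H^2(X)\otimes K$, so $\theta_a(u_i)\in M$. Hence $\theta_aK\subset M$. The entries of $L_a\circ$ lie in $M$ by (1). So \eqref{eq:ram} shows that $M$ is closed under $\theta_a$. These equations are the Ramanujan identities of $X$.

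Finally, $M$ has transcendence degree at most $h+\dim\cG$, which gives (4).
\end{proof}

\appendix
\section{Simple toric degenerations}\label{app}

By a \emph{simple toric degeneration} we mean a divisorial deformation of a toric log CY space whose dual intersection complex is positive and simple and has no self-intersecting cells \cite[Section 2]{GS2}. We use only the following properties, which hold in dimension three.

The canonical class is trivial. The open strata of the central fibre are tori $T_\tau$, indexed by the cells $\tau$. Condition (C1) holds outside a closed set, which meets $T_\tau$ only when $\dim\tau$ is $1$ or $2$. The intersection $Z_\tau$, if non-empty, is the zero set of a Laurent polynomial $f_\tau$ whose Newton polytope is a standard simplex. Near a point of $Z_\tau$, the total space is \'etale locally a smooth variety times the toric variety of the Cayley cone spanned by $\tau\times\{e_0\}$ and $\Delta_\tau\times\{e_1\}$. Here $\Delta_\tau$ is a standard simplex whose normal fan is refined by that of $\tau$. The character $e_0^*$ is $t$, and $e_1^*$ cuts out $Z_\tau$ in $T_\tau$.

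Resolutions of such families are also studied in \cite{Gon,CGR}. We need one that satisfies (C3).

\begin{proof}[Proof of Theorem \ref{thm:toric}]
Let $\varphi$ be a rational piecewise linear function on the dual complex, convex on each cell. After a base change, the vertices $v$ of the induced subdivision are integral and define monomial valuations. Choose $c>\max\varphi$, and take the relative Proj of the algebra of ideals
\[
\{f:\ v(f)\ge n(c-\varphi(v))\text{ for all }v\},\qquad n\geq0 .
\]
In the local models this is a crepant toric modification. The Cayley cone is divided into cones spanned by pairs $(\sigma,\Delta')$. Such a pair occurs when, for some linear form $l$, the function $\varphi-l$ is minimal exactly on $\sigma\subset\tau$ and $l$ is maximal exactly on $\Delta'\subset\Delta_\tau$. We choose $\varphi$ so that every pair has two properties.
\begin{itemize}
\item[(i)] If $\sigma$ lies in a proper face of $\tau$, then $\Delta'$ lies in the corresponding face of $\Delta_\tau$.
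\item[(ii)] The sum of the tangent lattices of $\sigma$ and $\Delta'$ is direct and saturated.
\end{itemize}

On each edge, let $\varphi$ have a single break, which is a strict minimum at the midpoint. On each polygon with $Z_\tau\ne\emptyset$, take the lower convex hull of these boundary values and of very negative values at some interior points. This ensures (i). We choose the interior points as follows.

Suppose that $\Delta_\tau$ is a segment, with primitive conormal $l_1$. Join the midpoints of the two edges parallel to $\Delta_\tau$ by a zigzag path through the interior, each of whose primitive directions has $l_1=1$. Give its vertices values that are strictly convex as a function of $l_1$. For $l$ proportional to $l_1$, the cell $\sigma$ is then a vertex or an edge of the path. This gives (ii).

Suppose that $\Delta_\tau$ is a triangle, with outer conormals $l_1,l_2,l_3$. Take a small homothetic copy of $\Delta_\tau$ around an interior point $o$. Interpolate by Minkowski combinations from $o$ to this copy, and from the copy to $\tau$. We get a nested family of polygons. For each $i$, draw a zigzag from $o$ to the midpoint of the edge of $\tau$ with conormal $l_i$. Let it cross each polygon of the family in the interior of the edge with conormal $l_i$, and let its primitive directions have $l_i=1$. Such a path can start at $o$ if $o$ is placed like $(1,1)$ in the triangle with vertices $(0,0),(4,0),(0,4)$. Mark the points where the three paths meet those polygons on which some path bends. Give equal values to marked points on the same polygon, increasing so fast that they are strictly convex in $l_i$ along the $i$-th path. For $l$ a positive multiple of $l_i$, the cell $\sigma$ is a vertex or an edge of the $i$-th path. For $l=0$ it is $o$. This gives (ii).

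On the remaining cells, take the lower convex hull of the boundary values. By (ii), each cone is the product of the cone over $\sigma$ and a smooth cone. So (C1) holds, and (C2) holds by crepancy.

It remains to check (C3). Let $\sigma$ meet the interior of $\tau$. By (i), its open stratum $U_\sigma$ lies over $T_\tau$. Over $T_\tau\setminus Z_\tau$ it is a torus torsor. The complement is a normal crossing divisor with one component for each vertex of $\Delta_\tau$ adjacent to $\sigma$. The open strata of this divisor are torus torsors over $Z_\tau$, which is a point or an affine rational curve. So $W_jH^j(U_\sigma)$ is spanned by products of the classes of these components. By (ii), their rays are linearly independent modulo the span of $\sigma$. Hence each component is a rational combination of the divisors of $f_\tau$ and of characters, and its class is zero. This proves (C3).

If the family is given over $\C[[t]]$, spread it out, together with its finitely many charts, over a ring of finite type. Artin approximation then replaces it by a family over a curve with the same central fibre and the same local models. The general fibre changes only by a deformation, so Theorem \ref{thm:main} applies.
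\end{proof}

\end{document}
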